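# Condition (Ψ) is necessary for solvability at every multiplicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P$ be a square system of classical pseudodifferential operators with $C^\infty$ symbol and principal symbol $p$. We prove that solvability of $P$ forces certain winding numbers of $\det p$ to be nonpositive. Nothing is assumed about the lower order terms or the Jordan structure of $p$, and the multiplicities may vary. In particular, if $\det p=e\lambda^k$ with $e\neq0$, then $\lambda$ must satisfy the Nirenberg–Treves condition (Ψ). Cardoso and Treves proved this in 1974 for scalar operators with $k=2$ and sign changes of finite order. We also obtain a Weyl-type lower bound for the number of approximate null solutions of the adjoint.

## 1. Introduction

Let $X\subset\mathbb R^n$ be open. Let $P$ be a properly supported $N\times N$ system of classical pseudodifferential operators of order $m$ on $X$, with principal symbol $p$.

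Let $K\subset T^*X\setminus0$ be a closed, compactly based cone. We call $P$ *solvable at $K$* if there is an integer $N_0$ such that for every $f\in H^{\rm loc}_{(N_0)}$ some $u\in\mathcal D'$ satisfies $WF(Pu-f)\cap K=\emptyset$. Ordinary local solvability at a compact subset of $X$, with $C^\infty$ data and distribution solutions, implies solvability at the cone over that set. This is [H, Theorem 26.4.2], whose proof applies unchanged to systems.

Write $H_r=\partial_\xi r\cdot\partial_x-\partial_xr\cdot\partial_\xi$. A function $\lambda$ satisfies *condition* (Ψ) if there is no smooth nonvanishing $b$ for which $\operatorname{Im}(b\lambda)$ changes sign from $-$ to $+$ along an integral curve of $H_{\operatorname{Re}(b\lambda)}$ in $\{\operatorname{Re}(b\lambda)=0\}$.

### 1.1 The problem and earlier results

At multiple characteristics, solvability generally depends on the lower order terms. The question is whether they can ever repair a violation of (Ψ).

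> **Problem.** Suppose that $p=e\lambda^k$, or $\det p=e\lambda^k$ for a system, where $e\ne0$ and $\lambda$ violates (Ψ). Is $P$ nonsolvable for every choice of lower order terms?

The following cases were known.

- For $N=k=1$ the answer is yes, by Moyer and Hörmander [H, Theorem 26.4.7]. Dencker [D1] proved that (Ψ) is also sufficient for operators of principal type.
- Cardoso and Treves [CT] treated $N=1$, $k=2$ with arbitrary lower order terms, when the sign change has finite order.
- Higher multiplicities were studied under additional hypotheses on the lower order terms, the dimension, or the analyticity of the coefficients. See Goldman [Go], Ōkaji [O], Gramchev [Gr], Cicognani–Zanghirati [CZ], and the book [MR].
- Dencker [D2, Theorems 2.7 and 2.9] treated systems of principal type with constant characteristics, where the vanishing eigenvalue has no Jordan blocks. He also treated the operators $L^k+\sum_{j<k}A_jL^j$ with $L$ of order 1 and $A_j$ of order 0, a form which imposes a Levi condition. Dencker and Wittsten [DW] gave semiglobal versions and studied the ranges of these operators.

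To my knowledge, the problem for smooth symbols and arbitrary lower order terms has remained open for general $k$. For sign changes of infinite order, it was open already when $N=1$ and $k=2$.

### 1.2 Results

We answer the problem affirmatively, as a special case of a topological necessary condition that needs no factorization of $\det p$. A function is called *flat* at a point if it vanishes there to infinite order.

**Definition.** Let $q$ be a smooth complex function on an open subset of $T^*\mathbb R^n$. A *test arc* for $q$ is an injective integral curve $\gamma:[t_0,t_1]\to\{r=0\}$ of $H_r$, where $t_0<t_1$ and $r$ is smooth and real, such that:

1. near $\gamma$, the zeros of $q$ lie in $\{r=0\}$;
2. $q\neq0$ at both endpoints of $\gamma$;
3. $q$ is not flat at any point of $\gamma$.

By Darboux's theorem and the flow of $H_r$, there are symplectic coordinates $(t,\tau,y)$ near $\gamma$, with $y\in\mathbb R^{2n-2}$, such that $\tau=r$, $H_r=\partial_t$ and $\gamma(t)=(t,0,0)$. A *box* around $\gamma$ is a set
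$$\Delta\times\overline B,\qquad \Delta=[t_0,t_1]\times[-\epsilon,\epsilon],$$
where $B$ is an open ball centred at $y=0$. We take it so small that $q$ is nowhere flat on it and
$$\{q=0\}\cap(\Delta\times\overline B)\subset[t_0',t_1']\times\{0\}\times\overline B,\qquad t_0<t_0'<t_1'<t_1.\tag{1}$$

The *index* $\operatorname{ind}_\gamma q$ is the winding number of $q(\cdot,\cdot,y)$ along $\partial\Delta$, taken **clockwise** in the $(t,\tau)$-plane. Thus the loop follows $\gamma$ on the side $r>0$ and returns on the side $r<0$.

The index does not depend on $y$. It is additive under products, vanishes for functions without zeros, and changes sign under complex conjugation. For real $f$,
$$\operatorname{ind}_\gamma(r+if)=\tfrac12\big(\operatorname{sgn}f(\gamma(t_1))-\operatorname{sgn}f(\gamma(t_0))\big).\tag{2}$$

**Theorem 1.** *If $P$ is solvable at $K$, then $K$ has a conic neighbourhood $U$ such that*
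$$\operatorname{ind}_\gamma(\det p)\le0$$
*for every test arc $\gamma\subset U$ for $\det p$. If $P$ is a differential system and $K$ is the cone over a compact subset of $X$, then $U$ can be chosen so that all these indices are $0$.*

**Corollary 2.** *Suppose that $\det p=e\lambda^k$ in a conic neighbourhood of $K$, where $k\geq1$, the functions $e,\lambda$ are smooth, and $e$ has no zeros. If $P$ is solvable at $K$, then $\lambda$ satisfies (Ψ) in a conic neighbourhood of $K$.*

This settles the Problem. It covers every system whose vanishing eigenvalue has constant algebraic multiplicity, whatever its Jordan blocks.

No stronger condition on $\lambda$ can be necessary. If $L$ is a first order operator of principal type satisfying (Ψ) near a point, then $L^k$ is solvable near that point [D2, Theorem 2.9].

Theorem 1 also covers variable multiplicities. In both of the following examples the lower order terms are arbitrary.

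**Example A.** Let $p=\tau I+iF(t,x,\xi)$ near a segment in the $t$-direction on which $\tau=0$. Suppose that $F$ has only real eigenvalues $\mu_1\le\dots\le\mu_N$ and is invertible at the endpoints. Then $\det p=\prod(\tau+i\mu_j)$, so by (2) the index is the spectral flow of $F$. Hence $P$ is nonsolvable if $F$ has more positive eigenvalues at the end of the segment than at the start.

**Example B.** Let $j$ be odd, and let $f$ be smooth and real with $f(t_0,x_0)f(t_1,x_0)<0$. No differential operator on $\mathbb R^2$ with principal part $D_t^j+if(t,x)D_x^j$ is solvable at $[t_0,t_1]\times\{x_0\}$. Indeed, the index of the arc with $\tau=0$, $\xi=1$ is $\pm1$.

We deduce Theorem 1 from a quantitative semiclassical result. Let $b^w=b^w(x,hD)$ denote Weyl quantization on $\mathcal H=L^2(\mathbb R^n;\mathbb C^N)$.

**Theorem 3.** *Let $A=a_h^w$, where $a_h=a+O(h)$ in $\mathcal S(\mathbb R^{2n};\mathbb C^{N\times N})$ and $a\in C_0^\infty$. Let $\gamma$ be a test arc for $q=\det a$, with box $\Delta\times\overline B$. Let $\psi\in C_0^\infty(\mathbb R^{2n};\mathbb R)$ equal $1$ near the box, and suppose that $q$ is nowhere flat on $\operatorname{supp}\psi$. For $M>0$, let $D_M(h)$ be the number of eigenvalues of $A^*A+(I-\psi^w)^2$ below $h^{2M}$. Then*
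$$\liminf_{h\to0}\,(2\pi h)^{n-1}D_M(h)\ \ge\ -\operatorname{ind}_\gamma(q)\,\operatorname{vol}(B).$$

When $n=1$ we set $\operatorname{vol}(B)=1$.

### 1.3 Method

We use a range estimate of Dencker and Wittsten [DW]. They turn a statement about the range of a system into an a priori estimate for its adjoint, reduce to a scalar symbol, and contradict the estimate with a large family of exponentially localized approximate null solutions.

Their scalar symbol is an eigenvalue, and their family is built by a WKB construction, which uses the principal type hypothesis. Our scalar symbol is the determinant, and we count the approximate null solutions without constructing them. To do so, we compare an operator determinant before and after conjugation by an exponential weight.

The functional $\Phi$ below, its first variation and its subharmonicity come from Melin and Sjöstrand [MS], who used it to bound determinants from above for analytic symbols. The regularization of the logarithm follows Hager and Sjöstrand [HS]. Two further ingredients make these tools apply to solvability. Lemma 6 permits weights of size $\exp(h^{\varepsilon-1})$ for symbols that are merely smooth. Inequality (8) lets us use a one-sided, microlocal estimate.

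## 2. Preliminaries

We write $\|\cdot\|_1$ for the trace norm. We use the following standard facts [DS, Chapters 7 and 9; Z], valid for $b,b'$ in bounded subsets of $\mathcal S$.

- $\|b^w\|\le\sup\|b\|+o(1)$, $\ \|b^w\|_1\le Ch^{-n}$, and $\operatorname{tr}b^w=(2\pi h)^{-n}\int\operatorname{tr}b$.
- The symbol of $b^wb'^w$ is $bb'+O(h)$ in $\mathcal S$. It is $O(h^\infty)$ if the supports are a fixed positive distance apart.
- If $b$ is scalar, the symbol of $\frac ih[b^w,b'^w]$ is $H_bb'+O(h)$ in $\mathcal S$.

Each estimate of finite order involves only finitely many seminorms.

**Lemma 4.** *Let $q\in C^\infty(\mathbb R^{2n})$ be nowhere flat on a compact set $Y$. There are $c\in(0,1)$, $C>0$ and a neighbourhood $\mathcal N$ of $q$ in $C^\infty$ such that, for $f,\tilde f\in\mathcal N$ and $\beta>0$,*
$$\operatorname{vol}(Y\cap\{|f|\le\beta\})\le C\beta^c,\qquad \int_Y\log\Big(1+\frac\beta{|f|}\Big)\le C\beta^c,\tag{3}$$
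$$\big\|\log|f|\big\|_{L^2(Y)}\le C,\qquad \int_Y\big|\log|f|-\log|\tilde f|\big|\le C\sup_Y|f-\tilde f|^c.\tag{4}$$

*Proof.* At each point of $Y$, some directional derivative of $\operatorname{Re}q$ or $\operatorname{Im}q$, of some order $j\ge0$, is nonzero. On a small ball, the same derivative is bounded away from zero for all $f$ close to $q$.

If $j=0$, the sublevel set in that ball is empty for small $\beta$. If $j\ge1$, apply the following classical estimate on each line in the given direction: a real function with $|u^{(j)}|\ge1$ on an interval satisfies $|\{|u|\le\beta\}|\le C_j\beta^{1/j}$ there (see [CCW]). Fubini's theorem and a finite covering give the first bound in (3).

By the layer-cake formula, the integral in (3) is at most $C\beta^c\int_0^\infty(e^v-1)^{-c}dv$, which is finite. The $L^2$ bound follows in the same way, since we may take $\mathcal N$ uniformly bounded on $Y$. Finally, with $\beta=\sup_Y|f-\tilde f|$,
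$$\big|\log|f|-\log|\tilde f|\big|\le\log(1+\beta/|f|)+\log(1+\beta/|\tilde f|).\qquad\square$$

**Lemma 5.** *There is an integer $L=L(n)\ge1$ with the following property. Let $b$ range over a bounded set of Hermitian matrix symbols in $C_0^\infty(\mathbb R^{2n})$. Let $S$ be self-adjoint with $\|S-I-b^w\|_1=O(h^{1-n})$. If $F$ is smooth, supported in a fixed bounded interval, and $F(1)=0$, then*
$$\Big|(2\pi h)^n\operatorname{tr}F(S)-\int\operatorname{tr}F(I+b)\Big|\le Ch\|F\|_{C^L}.$$

*Proof.* For $\zeta\in\mathbb R$ put $V(\zeta)=I+(e^{i\zeta b}-I)^w$. The symbol $e^{i\zeta b}-I$ has fixed compact support, and its derivatives of order $j$ are $O(\langle\zeta\rangle^j)$. The calculus therefore gives, for some $L'=L'(n)$,
$$\|V'(\zeta)-i(S-I)V(\zeta)\|_1\le Ch^{1-n}\langle\zeta\rangle^{L'}.$$
Since $V(0)=I$, Duhamel's formula yields
$$\|e^{i\zeta(S-I)}-I-(e^{i\zeta b}-I)^w\|_1\le Ch^{1-n}\langle\zeta\rangle^{L'+1}.$$
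Multiply the operator on the left by $(2\pi)^{-1}e^{i\zeta}\widehat F(\zeta)$, whose integral is $F(1)=0$. Integrating in $\zeta$ and taking traces proves the claim with $L=L'+3$. $\square$

## 3. A determinant inequality

This section uses no test arc. Let $A=a_h^w$ and $q=\det a$ be as in Theorem 3. Let $\psi\in C_0^\infty$ be real, with $q$ nowhere flat on $Y=\operatorname{supp}\psi$. Take $c,\mathcal N$ from Lemma 4 and $L$ from Lemma 5, and fix an integer
$$J\ge2+4(L+1)/c.\tag{5}$$

Let $g\in C_0^\infty(\mathbb R^{2n};[0,1])$ be such that $\psi=1$ near $\operatorname{supp}g$. Put $\chi=g^2$ and $H=H_\chi$. For $z\in\mathbb C$ define
$$a_z=\sum_{j<J}\frac{z^j}{j!}H^ja,\qquad q_z=\sum_{j<J}\frac{z^j}{j!}H^jq,\qquad \Phi(z)=\int_{Y}\log\Big|\frac{q_z}{q}\Big|.$$
Outside $\operatorname{supp}\chi$ we have $a_z=a$ and $q_z=q$. Choose $z_0>0$ so that $q_z\in\mathcal N$ for $|z|\le z_0$, and $q\circ\exp(zH)\in\mathcal N$ for real $|z|\le z_0$. Then $\Phi(z)$ is finite for $|z|\le z_0$.

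The polynomials $\det a_z$ and $q_z$ have the same Taylor coefficients in $z$ of order less than $J$, namely those of $q\circ\exp(zH)$. Hence, uniformly on $\mathbb R^{2n}$,
$$\det a_z=q_z+O(|z|^J),\qquad |z|\le z_0.\tag{6}$$

Set
$$G=(g^w)^2,\qquad s=h^{1/J},\qquad W=e^{-sG/h}.$$
Then $G\ge0$ is of trace class, $\|G\|\le1+o(1)$, and $0<W\le I$.

The norm of $W^{-1}$ may grow faster than any power of $1/h$, so we cannot control $WAW^{-1}$ directly. A negligible modification of $A$ removes this difficulty.

**Lemma 6.** *There is a trace class operator $\widetilde A$ such that*
$$\|\widetilde A-A\|_1=O(h^\infty),\qquad \|W\widetilde AW^{-1}\|=O(1),\qquad \|W\widetilde AW^{-1}-a_{is}^w\|_1=O(h^{1-n}).$$

*Proof.* Put $A(z)=e^{izG/h}Ae^{-izG/h}$. For fixed $h$ this is an entire trace class valued function, bounded on horizontal strips.

Let $\delta=\frac ih[G,\cdot\,]$. The symbol of $G$ is scalar and equals $\chi+O(h)$ in $\mathcal S$. Therefore $\delta^jA$ has symbol $H^ja+O(h)$ in $\mathcal S$ for every $j$. For real $t$, the derivative $A^{(j)}(t)$ is unitarily equivalent to $\delta^jA$. Taylor's formula gives, for every $l$,
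$$\Big\|A(t)-\sum_{j<l}\frac{t^j}{j!}\delta^jA\Big\|_1\le C_l|t|^lh^{-n},\qquad t\in\mathbb R.\tag{7}$$

Choose $\varphi$ with $\widehat\varphi\in C_0^\infty(\mathbb R)$ equal to $1$ near $0$. Then $\varphi$ is entire and rapidly decreasing on horizontal strips. Moreover $\int\varphi=1$, and $\int t^j\varphi\,dt=0$ for $j\ge1$. Define
$$\widetilde A=\int_{\mathbb R}A(st)\varphi(t)\,dt.$$
By (7), $\|\widetilde A-A\|_1\le C_ls^lh^{-n}$ for every $l$. This proves the first assertion.

Shifting the contour gives
$$W\widetilde AW^{-1}=\int_{\mathbb R} A(st+is)\varphi(t)\,dt=\int_{\mathbb R}A(st)\varphi(t-i)\,dt.$$
The last integral has norm at most $C\|A\|$, which proves the second assertion. Another contour shift gives
$$\int t^j\varphi(t-i)\,dt=\int(t+i)^j\varphi(t)\,dt=i^j.$$
So (7) with $l=J$ shows that $W\widetilde AW^{-1}$ differs from $\sum_{j<J}(is)^j\delta^jA/j!$ by $O(s^Jh^{-n})=O(h^{1-n})$ in trace norm. That sum has symbol $a_{is}+O(h)$ in $\mathcal S$. $\square$

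**Proposition 7.** *For every $M>0$,*
$$\liminf_{h\to0}\,(2\pi h)^{n-1}D_M(h)\ \ge\ -\frac1{2\pi}\limsup_{s\to0+}\frac{\Phi(is)}s.$$

*Proof.* Write $D=D_M(h)$ and $E=I-\psi^w$. The operator $A^*A+E^2$ differs from $I$ by a trace class operator, so $D$ is finite for $h<1$. We may assume that the lower limit is finite, and restrict to a sequence $h\to0$ that attains it. Then $D=O(h^{1-n})$.

Let $\Pi$ be the spectral projection of $A^*A+E^2$ for $[0,h^{2M})$. Its range $\mathcal V$ has dimension $D$.

*Step 1: two injective operators.* Put $w=e^{-s\|G\|/h}$, and let $\mathbf W=W\oplus I\oplus wI$ on $\mathcal H\oplus\mathcal H\oplus\mathcal V$. Define operators from $\mathcal H$ to this space by
$$T=\begin{pmatrix}\widetilde A\\ EW\\ \Pi\end{pmatrix},\qquad T_1=\mathbf WTW^{-1}=\begin{pmatrix}W\widetilde AW^{-1}\\ E\\ w\Pi W^{-1}\end{pmatrix}.$$
Let $S=T^*T$ and $S_1=T_1^*T_1$.

Since $\psi=1$ near $\operatorname{supp}g$, we have $\|EG\|_1=O(h^\infty)$. By the spectral theorem, $W-I=GZ$ with $\|Z\|\le s/h$. Hence $\|EW-E\|_1=O(h^\infty)$. Together with Lemma 6, this gives
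$$S=A^*A+E^2+\Pi+O(h^\infty)$$
in trace norm. In particular, $S\ge h^{2M}/2$ for small $h$.

Both $\Pi$ and $w\Pi W^{-1}$ have norm at most $1$ and rank at most $D=O(h^{1-n})$. Put
$$\sigma_z=a_z^*a_z+(1-\psi)^2I.$$
Lemma 6 and the calculus give
$$\|S-\sigma_0^w\|_1+\|S_1-\sigma_{is}^w\|_1=O(h^{1-n}).$$
Thus Lemma 5 applies to $S$ and $S_1$. The spectra of $S$, $S_1$ and of the matrices $\sigma_0$, $\sigma_{is}$ lie in a fixed interval $[0,\Lambda]$.

*Step 2: an exact inequality for the Fredholm determinants.* Write $T=\mathcal US^{1/2}$, where $\mathcal U$ is an isometry. Then
$$S_1=W^{-1}S^{1/2}\,(\mathcal U^*\mathbf W^2\mathcal U)\,S^{1/2}W^{-1},$$
and each of these five factors differs from $I$ by a trace class operator.

The operator $I-\mathbf W^2$ is nonnegative, of trace class, and of norm less than $1$. By the min–max principle, the $j$th largest eigenvalue of its compression $\mathcal U^*(I-\mathbf W^2)\mathcal U$ is at most its own $j$th largest eigenvalue. Therefore
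$$\det(\mathcal U^*\mathbf W^2\mathcal U)\ge\det\mathbf W^2=w^{2D}(\det W)^2.$$
Multiplicativity of the determinant now gives
$$\log\det S_1-\log\det S\ \ge\ -2Ds\|G\|/h.\tag{8}$$

*Step 3: estimates for the determinants.* Let $\alpha=s^{4/c}$. By (5),
$$\alpha^{c/2}=s^2,\qquad h\alpha^{-L-1}\le s^2,\qquad s^J\le\alpha^{1/2}.\tag{9}$$
Fix $\kappa\in C_0^\infty((-2,2);[0,1])$ equal to $1$ on $[-1,1]$. For $0\le\mu\le\Lambda$ put
$$F(\mu)=\log\big(\mu+\alpha\kappa(\mu/\alpha)\big).$$
For small $h$ we have $F(1)=0$. Cutting off at scale $\alpha$ to the left of $0$, we extend $F$ to a function in $C_0^\infty((-1,\Lambda+1))$ with $\|F\|_{C^L}\le C\alpha^{-L-1}$. On $(0,\Lambda]$,
$$\log\mu\le F(\mu)\le\log(\mu+\alpha).\tag{10}$$
Since $F(\mu)=\log\mu$ for $2\alpha\le\mu\le\Lambda$, we also have
$$F(\mu)-\log\mu\le C\log(1/h)\,\kappa\Big(\frac{\mu}{2\alpha}\Big)\qquad\text{for } h^{2M}/2\le\mu\le\Lambda.\tag{11}$$

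If $\sigma_0(\rho)$ has an eigenvalue below $4\alpha<1$, then $\rho\in Y$ and $|q(\rho)|\le C\alpha^{1/2}$. So Lemma 5, (3) and (9) give
$$(2\pi h)^n\operatorname{tr}\kappa\Big(\frac S{2\alpha}\Big)\le C\alpha^{c/2}+Ch\alpha^{-L}\le Cs^2.$$
Apply (11) to the eigenvalues of $S$ and (10) to those of $S_1$, and use Lemma 5 for $F$. We obtain
$$(2\pi h)^n\log\det S\ \ge\int\operatorname{tr}F(\sigma_0)-Cs^2\log(1/h),$$
$$(2\pi h)^n\log\det S_1\le\int\operatorname{tr}F(\sigma_{is})+Cs^2.$$

The two integrands agree outside $\operatorname{supp}\chi$. On $\operatorname{supp}\chi$ we have $\sigma_z=a_z^*a_z$. There (10) gives $\operatorname{tr}F(\sigma_0)\ge2\log|q|$, while (10), (6) and (9) give
$$\operatorname{tr}F(\sigma_{is})\le\log\det(a_{is}^*a_{is}+\alpha I)\le\log\big(|\det a_{is}|^2+C\alpha\big)\le2\log\big(|q_{is}|+C\alpha^{1/2}\big).$$
By (3), dropping the term $C\alpha^{1/2}$ changes the integral by at most $C\alpha^{c/2}=Cs^2$. Hence
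$$(2\pi h)^n(\log\det S_1-\log\det S)\le2\Phi(is)+Cs^2\log(1/h).\tag{12}$$

*Step 4: conclusion.* Combining (8) with (12) and dividing by $2s$, we get
$$2\pi\|G\|\,(2\pi h)^{n-1}D\ \ge\ -\frac{\Phi(is)}s-Cs\log(1/h).$$
Since $s=h^{1/J}$ and $\|G\|\le1+o(1)$, the proposition follows. $\square$

## 4. The winding number: proof of Theorem 3

Assume the hypotheses of Theorem 3 and work in the coordinates of the box. They are symplectic, so the volume element is $dt\,d\tau\,dy$. Take
$$g=g_1(t,\tau)\,g_2(y),$$
where $g_1\in C_0^\infty(\operatorname{int}\Delta;[0,1])$ equals $1$ near $[t_0',t_1']\times\{0\}$, and $g_2\in C_0^\infty(B;[0,1])$. With $\chi_j=g_j^2$,
$$H=\chi_2H_{\chi_1}+\chi_1H_{\chi_2},\qquad H_{\chi_1}=\partial_\tau\chi_1\,\partial_t-\partial_t\chi_1\,\partial_\tau.$$

**Proposition 8.** *With this choice of $g$,*
$$\limsup_{s\to0+}\frac{\Phi(is)}s\le2\pi\operatorname{ind}_\gamma(q)\int_B\chi_2\,dy.$$

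*Proof.* Let $\Delta_\ell=[t_0'-\ell,t_1'+\ell]\times[-\ell,\ell]$, with $\ell>0$ so small that $\chi_1=1$ near $\Delta_\ell$. Write $\Phi=\Phi_{\rm out}+\Phi_{\rm in}$, where the two terms are the integrals of $\log|q_z/q|$ over $(\Delta\setminus\Delta_\ell)\times B$ and over $\Delta_\ell\times B$.

*The outer part.* By (1), $q$ has no zeros on the closure of the outer region. There $\omega=\operatorname{Im}(dq/q)$ is a smooth closed 1-form, and
$$\log|q_{is}/q|=-s\,\omega(H)+O_\ell(s^2).$$

For fixed $(t,\tau)\in\Delta\setminus\Delta_\ell$, the form $\omega$ is exact on the ball $B$. The field $H_{\chi_2}$ is divergence free and compactly supported in $B$. Hence $\int_B\omega(H_{\chi_2})\,dy=0$.

For fixed $y$ we have $\omega(H_{\chi_1})\,dt\wedge d\tau=\omega\wedge d\chi_1=-d(\chi_1\omega)$. Orient $\partial\Delta_\ell$ counterclockwise. Stokes' theorem gives
$$\int_{\Delta\setminus\Delta_\ell}\omega(H_{\chi_1})\,dt\,d\tau=\oint_{\partial\Delta_\ell}\omega=-2\pi\operatorname{ind}_\gamma q.$$
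Consequently
$$\Phi_{\rm out}(is)=2\pi s\operatorname{ind}_\gamma(q)\int_B\chi_2\,dy+O_\ell(s^2).\tag{13}$$

*The inner part.* All constants below are independent of $\ell$. By (4), $\Phi_{\rm in}$ is continuous for $|z|\le z_0$. It is subharmonic, because $q_z(\rho)$ is a polynomial in $z$ for each $\rho$. The region $\Delta_\ell\times B$ has volume $O(\ell)$, so (4) and the Cauchy–Schwarz inequality give
$$|\Phi_{\rm in}(z)|\le C\ell^{1/2},\qquad|z|\le z_0.\tag{14}$$

On $\Delta_\ell\times B$ we have $H=H_{\chi_2}$. The flow of $H$ therefore preserves this set and its volume element. Thus, for real $z$,
$$\Phi_{\rm in}(z)=\int_{\Delta_\ell\times B}\big(\log|q_z|-\log|q\circ\exp(zH)|\big).$$
We have $q_z-q\circ\exp(zH)=O(|z|^J)$, and $cJ\ge3$ by (5). So (4) yields $|\Phi_{\rm in}(z)|\le C|z|^3$ for real $z$. Taking a weighted geometric mean with (14), we get
$$|\Phi_{\rm in}(z)|\le C\ell^{1/6}z^2,\qquad z\in[-z_0,z_0].\tag{15}$$

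The harmonic function $v(z)=\operatorname{Re}(z^2)+2z_0\operatorname{Im}z$ equals $z^2$ on the real axis. It is at least $z_0^2$ on the upper semicircle $|z|=z_0$. By (14), (15) and the maximum principle, $\Phi_{\rm in}\le C\ell^{1/6}v$ in the upper half-disc. In particular,
$$\Phi_{\rm in}(is)\le C\ell^{1/6}s,\qquad 0<s<z_0.$$
Add this to (13) and divide by $s$. Letting first $s\to0$ and then $\ell\to0$ proves the proposition. $\square$

Propositions 7 and 8 give
$$\liminf_{h\to0}(2\pi h)^{n-1}D_M(h)\ge-\operatorname{ind}_\gamma(q)\int_B\chi_2\,dy.$$
The left side does not depend on $\chi_2$. Letting $\chi_2$ increase to $1$ on $B$ proves Theorem 3. $\square$

## 5. Proofs of Theorem 1 and Corollary 2

We use the range estimate [DW, Lemma 4.2] with $Q=I$; the scalar version is in [H, §26.4]. Suppose that $P$ is solvable at $K$, and that $X'\Subset X$ is open with $K\subset T^*X'$. Then there are positive integers $N_0,\nu$ and a properly supported pseudodifferential system $R$, with $WF(R)\cap K=\emptyset$, such that
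$$\|v\|_{(-N_0)}\le C\big(\|P^*v\|_{(\nu)}+\|v\|_{(-N_0-1)}+\|Rv\|_{(0)}\big),\qquad v\in C_0^\infty(X';\mathbb C^N).\tag{16}$$

**Proof of Theorem 1.** Let $U=(T^*X'\setminus0)\setminus WF(R)$. Suppose that $\gamma\subset U$ is a test arc for $\det p$ with positive index. Choose a box around $\gamma$ inside $U$, and real cutoffs as follows:

- $\psi\in C_0^\infty(U)$ equals $1$ near the box, and $\det p$ is nowhere flat on $\operatorname{supp}\psi$;
- $\theta\in C_0^\infty(U)$ equals $1$ near $\operatorname{supp}\psi$;
- $\phi\in C_0^\infty(X')$ equals $1$ near the projection of $\operatorname{supp}\theta$.

Let $\sigma_{P^*}$ be the full symbol of $P^*$. Let $A$ be the standard semiclassical quantization of
$$\theta(x,\xi)\,h^m\sigma_{P^*}(x,\xi/h).$$
Since $\xi\neq0$ on $\operatorname{supp}\theta$, the Weyl symbol of $A$ is $\theta p^*+O(h)$ in $\mathcal S$. The lower order terms of $P$ enter only through this $O(h)$.

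Near $\operatorname{supp}\psi$ we have $\det(\theta p^*)=\overline{\det p}$, which has negative index along $\gamma$. By Theorem 3, for every $M>0$ and all small $h$ there is $u$ with
$$\|u\|=1,\qquad\|Au\|\le h^M,\qquad\|u-\psi^wu\|\le h^M.$$

Put $v=\phi\,\psi^wu\in C_0^\infty(X';\mathbb C^N)$. Then $\|v-u\|=O(h^M)$, and hence $\|Av\|=O(h^M)$. Modulo $O(h^\infty)$ in every Sobolev space, $v$ is semiclassically localized in $\operatorname{supp}\psi$. This set is compact and disjoint from $\{\xi=0\}$, from $WF(R)$ and from $\operatorname{supp}(1-\theta)$. The calculus therefore gives, for each fixed $j\in\mathbb R$,
$$\|v\|_{(j)}\asymp h^{-j},\qquad\|Rv\|_{(0)}=O(h^\infty),\qquad\|h^mP^*v-Av\|_{(j)}=O(h^\infty).$$
It also gives $\|Av\|_{(\nu)}\le Ch^{-\nu}\|Av\|+O(h^\infty)$. Substituting in (16), we obtain
$$h^{N_0}\le C\big(h^{M-m-\nu}+h^{N_0+1}\big).$$
This is false for small $h$ if $M>N_0+m+\nu$. The first assertion follows.

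Now let $P$ be differential and $K$ the cone over a compact set. Shrink $U$ so that it is invariant under $\iota(x,\xi)=(x,-\xi)$. We have $\det p\circ\iota=\pm\det p$, and $\iota$ reverses the symplectic form. If $\gamma$ is a test arc with defining function $r$, then $\iota\circ\gamma$, traversed backwards, is a test arc with defining function $r\circ\iota$. Its loop is the reversed image of the loop of $\gamma$, so its index is $-\operatorname{ind}_\gamma(\det p)$. Both indices are nonpositive, so both vanish. $\square$

**Proof of Corollary 2.** Take $U$ from Theorem 1, small enough that $\det p=e\lambda^k$ in $U$. Suppose that (Ψ) fails in $U$. Then for some nonvanishing $b$ we can write $b\lambda=r+if$ with $r,f$ real, and there is an integral curve $\gamma$ of $H_r$ in $U\cap\{r=0\}$ with
$$f(\gamma(t_0))<0<f(\gamma(t_1)),\qquad t_0<t_1.$$

The curve is not constant, so $dr\ne0$ along it. If it is periodic, we remove full periods from $[t_0,t_1]$. Thus we may assume that $\gamma$ is injective.

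Since $\det p=eb^{-k}(r+if)^k$, its zeros near $\gamma$ lie in $\{r=0\}$ and have order $k$, and it does not vanish at the endpoints. So $\gamma$ is a test arc for $\det p$. By (2) and additivity, $\operatorname{ind}_\gamma(\det p)=k>0$. This contradicts Theorem 1. $\square$

## References

[CCW] A. Carbery, M. Christ, J. Wright, *Multidimensional van der Corput and sublevel set estimates*, J. Amer. Math. Soc. 12 (1999).

[CT] F. Cardoso, F. Treves, *A necessary condition of local solvability for pseudo-differential equations with double characteristics*, Ann. Inst. Fourier 24 (1974), no. 1, 225–292.

[CZ] M. Cicognani, L. Zanghirati, *On a class of unsolvable operators*, Ann. Scuola Norm. Sup. Pisa (4) 20 (1993), 357–369.

[D1] N. Dencker, *The resolution of the Nirenberg–Treves conjecture*, Ann. of Math. 163 (2006), 405–444.

[D2] N. Dencker, *On the solvability of systems of pseudodifferential operators*, arXiv:0801.4043.

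[DS] M. Dimassi, J. Sjöstrand, *Spectral Asymptotics in the Semi-Classical Limit*, Cambridge University Press, 1999.

[DW] N. Dencker, J. Wittsten, *On the microlocal properties of the range of systems of principal type*, arXiv:1108.2124.

[Go] R. Goldman, *A necessary condition for the local solvability of a pseudodifferential equation having multiple characteristics*, J. Differential Equations 19 (1975).

[Gr] T. Gramchev, *Nonsolvability for analytic partial differential operators with multiple complex characteristics*, J. Math. Kyoto Univ. 33 (1993).

[H] L. Hörmander, *The Analysis of Linear Partial Differential Operators IV*, Springer, 1985.

[HS] M. Hager, J. Sjöstrand, *Eigenvalue asymptotics for randomly perturbed non-selfadjoint operators*, Math. Ann. 342 (2008); arXiv:math/0601381.

[MR] M. Mascarello, L. Rodino, *Partial Differential Equations with Multiple Characteristics*, Akademie Verlag, 1997.

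[MS] A. Melin, J. Sjöstrand, *Determinants of pseudodifferential operators and complex deformations of phase space*, Methods Appl. Anal. 9 (2002); arXiv:math/0111292.

[O] T. Ōkaji, *The local solvability of partial differential operator with multiple characteristics in two independent variables*, J. Math. Kyoto Univ. 20 (1980).

[Z] M. Zworski, *Semiclassical Analysis*, American Mathematical Society, 2012.
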